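\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Wiener chaos and tensor powers in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp form of Pisier's holomorphic semigroup theorem. Every
Banach space $E$ has an exponent $r\in[2,\infty]$, finite exactly when $E$
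is $K$-convex, such that the Gaussian and the Rademacher chaos projections
on $L^p(E)$ both have exponential growth rate $(\max\{p,p',r\}-1)^{1/2}$,
for all $1<p<\infty$. The complex Mehler and noise operators are bounded
independently of the dimension inside one and the same lens, and grow
exponentially outside it. Every symmetric convolution semigroup on an
abelian group is analytic on $L^p(E)$ with at least the Gaussian angle. The
proofs rest on a general theorem: the growth rates of the $E$-valued norms
of tensor powers of matrices are the vector-valued norms associated with a
single Banach space.
\end{abstract}

\maketitle

\section{Introduction}

The projections $J_m$ onto the Wiener-It\^o chaoses need not be bounded on
$L^p(\Omega;E)$ when $E$ is a Banach space. Pisier \cite{Pi82} proved that if
$J_1$ is bounded, that is, if $E$ is $K$-convex, then $\|J_m\|\le C^m$. He
deduced this from the analyticity of symmetric convolution semigroups on
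$E$-valued $L^p$-spaces. The theorem is basic to the vector-valued Malliavin
calculus of Maas \cite{Ma}, where the projections and the
Ornstein-Uhlenbeck semigroup lead to Meyer's multiplier theorem and to
Meyer's inequalities of higher order.

Pisier's argument identifies neither the best constant $C$ nor the angle of
analyticity. For scalar functions both are known. Put
\[
 \theta_q:=\arccos|1-2/q|\quad(1<q\le\infty),\qquad
 \alpha(z):=\Big|\arg\frac{1-z}{1+z}\Big|\quad(|z|<1).
\]
The Mehler operator $T_z=\sum_m z^mJ_m$ is contractive on $L^p$ precisely in
the lens $\alpha(z)\le\theta_p$ \cite{We,Ep}, and the same holds on the
discrete cube \cite{We,IN}. Van Neerven \cite{vN} recently found that for
$E=L^q$ the Gaussian lens has angle $\min\{\theta_p,\theta_q\}$; see He
\cite{He} for the corresponding sector for general semigroups. For other
$K$-convex spaces, \cite{vN} bounds the angle from above in terms of type and
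cotype. The positive results in these papers come from inequalities with
constant one. Such inequalities are not available in a general $K$-convex
space, which need not even be reflexive.

We show that the picture for $L^q$ nevertheless holds in every Banach space.
Our main result is Theorem \ref{thm:main}. It attaches to $E$ one number
$r=r(E)\in[2,\infty]$ with the following properties. Let $1<p<\infty$ and
$\theta=\min\{\theta_p,\theta_r\}$. For Gaussian as well as for Rademacher
variables, the norm of $T_z$ on $E$-valued $L^p$-functions of $n$ variables is
\[
 \text{bounded in $n$ if }\alpha(z)<\theta,\qquad
 \text{exponentially large in $n$ if }\alpha(z)>\theta,
\]
and in both cases
\[
 \limsup_{m\to\infty}\|J_m\|_{\mathcal L(L^p(\Omega;E))}^{1/m}
 =\sqrt{\max\{p,p',r\}-1}.
\]
By Theorem \ref{thm:analytic}, every symmetric convolution semigroup on an
abelian group is bounded analytic of angle $\theta$. Thus in each individual
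Banach space the Gaussian case is the worst case of Pisier's theorem.

Estimates pass from Rademacher to Gaussian variables by the central limit
theorem \cite{Be}. The difficulty is the opposite direction. Decoupling, as
used in \cite{Ma}, compares chaoses of order $m$ only up to constants that are
exponential in $m$, so it cannot identify an exponential rate.

Our substitute is Theorem \ref{thm:stable}. For every $E$ and $p$ it provides a
Banach space $E_p^\infty$ such that
\[
 \lim_{n\to\infty}\|T^{\ot n}\ot I_E\|_{\ell^p(E)\to\ell^p(E)}^{1/n}
 =\|T\ot I\|_{\ell^p(E_p^\infty)\to\ell^p(E_p^\infty)}
 \qquad\text{for all matrices }T.
\]
A dimension-free estimate in $E$ with an arbitrary constant thereby becomes an
estimate in $E_p^\infty$ with constant one, which can be differentiated.
Theorem \ref{thm:change} compares these spaces for different exponents by an
entropy argument.

In Section \ref{sec:two} we differentiate the Gaussian inequality in
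$E_p^\infty$ and integrate it to a two-point inequality. This yields
subexponential bounds in $E$ on the discrete cube. In Sections
\ref{sec:analytic} and \ref{sec:chaos} we improve these to dimension-free
bounds, first in a sector and then in the lens. As an application we find the
exact exponential growth of the constants in the lemma behind Meyer's
multiplier theorem \cite[Lemma 6.4]{Ma}. Example \ref{ex:interp} shows that
$r(E)$ is not determined by the type and cotype indices of $E$. We do not decide
whether the bounds are dimension-free on the boundary of the lens.

\section{Preliminaries}

\subsection{Vector-valued extensions}

Banach spaces are complex, $E\ne\{0\}$, and $1<p<\infty$. Real spaces are
covered by complexification. For an operator $T$ between scalar $L^p$-spaces we
let $\|T\|_{p,E}\in[0,\infty]$ be the norm of $T\ot I_E$ between the
corresponding Bochner spaces. Matrices are always finite and act between
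spaces $\ell^p_a$. An operator on the $L^p$-space of a finite set with positive
weights is identified with a matrix by a diagonal isometry. We shall use that
\[
 \|S\ot T\|_{p,E}\le\|S\|_{p,E}\|T\|_{p,E},\qquad
 \|S\oplus T\|_{p,E}=\max\{\|S\|_{p,E},\|T\|_{p,E}\},
\]
and that $\|T\|_{p,\C}\le\|T\|_{p,E}\le\||T|\|_{p,\C}$, where $|T|=(|T_{ij}|)$.

\subsection{Gaussian and Rademacher chaos}

In the \emph{Gaussian case} we work on $\R^n$ with the standard Gaussian
measure $\gamma_n$, and $J_m^{(n)}$ is the projection onto the span of the
Hermite polynomials of degree $m$. In the \emph{Rademacher case} we work on
$\{-1,1\}^n$ with the uniform measure and use the Walsh functions of degree $m$.
In both cases we put
\[
 T_z^{(n)}:=\sum_{m\ge0}z^mJ_m^{(n)}=(T_z^{(1)})^{\ot n}.
\]
These operators are defined on $E$-valued polynomials, which are dense, and
their norms are computed there. A norm written without the superscript is the
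supremum over $n$. In the Gaussian case this is the norm on an infinite
dimensional Wiener space. For $-1\le z\le1$ the operator $T_z$ is a positive
contraction, and $T_{-1}$ is an isometry. In the Gaussian case
$(T_{e^{-t}})_{t\ge0}$ is the Ornstein-Uhlenbeck semigroup. In the Rademacher
case $T_z^{(1)}$ is the matrix
\[
 \tau_z:=\begin{pmatrix}u&v\\v&u\end{pmatrix},\qquad
 u:=\frac{1+z}2,\quad v:=\frac{1-z}2 .
\]
The letters $u,v$ keep this meaning throughout. On the open unit disc $\D$ we
have
\begin{equation}\label{eq:alpha}
 \tan\alpha(z)=\frac{2|\Im z|}{1-|z|^2}.
\end{equation}
In particular $\alpha(z)\le2\arctan|z|$, with equality for imaginary $z$.

We use Pisier's theorem \cite{Pi82} in the following form. If $E$ is
$K$-convex, then in the Rademacher case $\|T_{e^{-\zeta}}\|_{2,E}$ is bounded on
some sector $|\arg\zeta|<\delta$ with $\delta>0$.

\section{Tensor powers in Banach spaces}\label{sec:tensor}

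We first characterise the functions $T\mapsto\|T\|_{p,X}$. The result belongs
to the duality between operators and Banach spaces studied by Pisier
\cite[Section 4]{Pi10} and de la Salle \cite{dlS}, following Kwapie\'n and
Hernandez. As in \cite{dlS}, the space is produced by the Hahn-Banach theorem.

\begin{prop}\label{prop:realise}
Let $\nu$ be a nonnegative function on the matrices of all sizes such that
\begin{equation}\label{eq:axioms}
 \nu(ST)\le\nu(S)\nu(T),\quad \nu(S\oplus T)\le\max\{\nu(S),\nu(T)\},\quad
 \nu(T)\le\||T|\|_{p,\C}.
\end{equation}
Then there is a Banach space $X$ such that $\|T\|_{p,X}=\nu(T)$ for all $T$.
\end{prop}

\begin{proof}
The assumptions imply $\nu(cT)=|c|\nu(T)$. Fix a matrix $T$ with $a$ columns.
It suffices to find a space $X_T$ with $\|S\|_{p,X_T}\le\nu(S)$ for all $S$ and
$\|T\|_{p,X_T}\ge\nu(T)$, and to take the $\ell^p$-sum of these spaces.

Let $\M$ be the cone of finitely supported nonnegative measures on $\C^a$. To a
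representation $\mu=\sum_ic_i\delta_{x_i}$ we associate the matrix $R_\mu$ with
rows $c_i^{1/p}x_i$. Splitting or merging equal atoms, and inserting or deleting
atoms of mass zero, amount to multiplying $R_\mu$ on the left by a positive
contraction. Hence $N(\mu):=\nu(R_\mu)^p$ is well defined. So is the relation
$\mu'\preceq\mu$, meaning that $R_{\mu'}=SR_\mu$ for some $S$ with $\nu(S)\le1$.
By \eqref{eq:axioms},
\begin{equation}\label{eq:mono}
 \mu'\preceq\mu\quad\Longrightarrow\quad
 N(\mu'+\lambda)\le N(\mu+\lambda)\quad\text{for all }\lambda\in\M .
\end{equation}
The function $N$ is positively homogeneous and increasing. It is also
subadditive, because for $b>\nu(R)$ and $b'>\nu(R')$ we have
\[
 \binom R{R'}=\Big(\frac Rb\oplus\frac{R'}{b'}\Big)\binom{bI}{b'I},
\]
and the last factor is positive and has norm $(b^p+b'^p)^{1/p}$.

For $\xi$ in the real vector space $\M-\M$ we set
\[
 P(\xi):=\limsup_{\lambda\in\M}\big(N(\lambda+\xi)-N(\lambda)\big),
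\]
where $\M$ is directed by the usual order of measures. We have
$-N(\xi_-)\le P(\xi)\le N(\xi_+)$. The limit superior is unchanged when $\lambda$
is translated or dilated, so $P$ is sublinear. For $\mu,\lambda\in\M$,
\[
 \sum_{j=0}^{k-1}\big(N(\lambda+(j+1)\mu)-N(\lambda+j\mu)\big)
 \ge kN(\mu)-N(\lambda).
\]
Letting $k\to\infty$ we obtain $P(\mu)=N(\mu)$. Moreover, \eqref{eq:mono} gives
$P(\mu'-\mu)\le0$ whenever $\mu'\preceq\mu$.

Let $t_j$ be the rows of $T$ and let $\mu_T=\sum_j\delta_{t_j}$. Choose a linear
functional $\Phi\le P$ with $\Phi(\mu_T)=P(\mu_T)=\nu(T)^p$. It is increasing for
$\preceq$. In particular $\Phi(\delta_x)\ge0$, and $[x]:=\Phi(\delta_x)^{1/p}$
satisfies
\begin{equation}\label{eq:contr}
 \sum_j\Big[\sum_iS_{ji}x_i\Big]^p\le\sum_i[x_i]^p
 \qquad\text{whenever }\nu(S)\le1 .
\end{equation}
From $\delta_{cx}\preceq|c|^p\delta_x\preceq\delta_{cx}$ we get $[cx]=|c|[x]$.
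Applying \eqref{eq:contr} to the row $(t^{1/p'},(1-t)^{1/p'})$ and the vectors
$t^{1/p}x$, $(1-t)^{1/p}y$ shows that $[\,\cdot\,]^p$ is convex. Thus
$[\,\cdot\,]$ is a seminorm. Let $X_T$ be the quotient of $\C^a$ by its kernel.
By \eqref{eq:contr} and homogeneity, $\|S\|_{p,X_T}\le\nu(S)$ for all $S$. Finally,
the unit vectors $e_i$ satisfy $\sum_i[e_i]^p\le\nu(I)^p\le1$, whereas
$t_j=\sum_iT_{ji}e_i$ and $\sum_j[t_j]^p=\nu(T)^p$.
\end{proof}

By submultiplicativity the limit
\[
 \nu_{p,E}(T):=\lim_{n\to\infty}\|T^{\ot n}\|_{p,E}^{1/n}
 =\inf_{n\ge1}\|T^{\ot n}\|_{p,E}^{1/n}
\]
exists, and $\nu_{p,E}(T)\ge\|T\|_{p,\C}$. Describing such limits by duality is
in the spirit of Strassen's asymptotic spectrum \cite{St}. A different
regularisation of operator norms is computed in \cite{AM}.

\begin{thm}\label{thm:stable}
For every Banach space $E$ and $1<p<\infty$ there is a Banach space $E_p^\infty$
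such that $\|T\|_{p,E_p^\infty}=\nu_{p,E}(T)$ for all matrices $T$.
\end{thm}

\begin{proof}
The first and third conditions in \eqref{eq:axioms} are clear. Let $b$ exceed
$\nu_{p,E}(S)$ and $\nu_{p,E}(T)$. For some $C$ and all $k\ge0$, both
$\|S^{\ot k}\|_{p,E}$ and $\|T^{\ot k}\|_{p,E}$ are at most $Cb^k$. Up to
permutations of coordinates, $(S\oplus T)^{\ot n}$ is a direct sum of matrices
$S^{\ot k}\ot T^{\ot(n-k)}$. Its norm is therefore at most $C^2b^n$, which proves
the second condition.
\end{proof}

The space $E_p^\infty$ is not unique, and any choice will do. Our next result
allows us to change the exponent. Its proof combines Maurey's change of density
\cite{Mau} with the principle that conditioning on a random set of coordinates
removes correlations; see for instance \cite{RT}.

\begin{thm}\label{thm:change}
Let $1<s<p<\infty$ and $Y=\ell^s(E_s^\infty)$. Then $\nu_{p,E}(T)\le\|T\|_{p,Y}$
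for every square matrix $T$.
\end{thm}

\begin{proof}
Let $T$ be indexed by $[a]=\{1,\dots,a\}$. Put $X=E_s^\infty$ and $\beta=1/s-1/p$,
and let $\kappa>\kappa_0:=\|T\|_{p,Y}$. Probability vectors will act as diagonal
matrices. By H\"older's inequality, every finite vector-valued sequence $x$
satisfies
\begin{equation}\label{eq:holder}
 \|x\|_p=\max\{\|\sigma^\beta x\|_s:\sigma\text{ a probability vector}\}.
\end{equation}

\emph{Step 1.} We claim that for each probability vector $\pi$ on $[a]$ there is a
strictly positive one, $\sigma$, with
\begin{equation}\label{eq:density}
 \nu_{s,E}(\pi^\beta T\sigma^{-\beta})
 =\|\pi^\beta T\sigma^{-\beta}\|_{s,X}\le\kappa .
\end{equation}
A finite family $(x^k)$ in $X^a$ is an element of $Y^a$. By \eqref{eq:holder},
the function
\[
 \sigma\mapsto\kappa_0^s\sum_k\|\sigma^\beta x^k\|_s^s
 -\sum_k\|\pi^\beta Tx^k\|_s^s
\]
is nonnegative somewhere on the simplex. These functions form a convex cone, and
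they are continuous and concave since $0<s\beta<1$. By Ky Fan's lemma
\cite[9.10]{DJT} they are all nonnegative at one point $\sigma$. Mixing $\sigma$
with a small multiple of the uniform distribution gives \eqref{eq:density}.

\emph{Step 2.} Fix $\eps>0$. Choose a finite set $\Pi$ of probability vectors such
that every probability vector on $[a]$ is dominated by $e^\eps$ times a member of
$\Pi$. Step 1 provides one matrix for each member of $\Pi$. Grouping equal factors,
we see that every $t$-fold tensor product $S$ of these matrices satisfies
$\|S\|_{s,E}\le C(e^\eps\kappa)^t$, with $C$ independent of $S$ and $t$.

Let $f:[a]^t\to E$ and suppose that $h:=T^{\ot t}f\ne0$. Let $\mu$ be the
probability measure proportional to $\|h(\cdot)\|^p$, let $\pi$ be the product of
its marginals, and put $I(\mu):=\sum\mu\log(\mu/\pi)\ge0$. Jensen's inequality
gives
\[
 \|\pi^\beta h\|_s^s=\|h\|_p^s\sum_{\mu>0}\mu\,(\pi/\mu)^{s\beta}
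 \ge\|h\|_p^s\,e^{-s\beta I(\mu)} .
\]
On the other hand, dominating each marginal as above, we find a product measure
$\sigma$ with
$\|\pi^\beta h\|_s\le e^{\beta\eps t}C(e^\eps\kappa)^t\|\sigma^\beta f\|_s$.
Using \eqref{eq:holder} and $\beta<1$ we arrive at
\begin{equation}\label{eq:fibre}
 \|T^{\ot t}f\|_p\le C(e^{2\eps}\kappa)^te^{I(\mu)}\|f\|_p .
\end{equation}

\emph{Step 3.} Let $f:[a]^n\to E$ with $T^{\ot n}f\ne0$. For $A\subset[n]$ let
$f_A\neq0$ be the result of applying $T$ in the coordinates belonging to $A$. Fix
$A$, and let $\xi$ be a random point of $[a]^n$ whose law is proportional to
$\|f_A(\cdot)\|^p$. For $B\subset A$ we apply \eqref{eq:fibre} to
$f_{A\setminus B}$ with the coordinates in $B^c=[n]\setminus B$ frozen. We move
$e^{I(\mu)}$ to the left, sum the $p$-th powers and use Jensen's inequality for
the law of $\xi_{B^c}$. This gives
\begin{equation}\label{eq:block}
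 \|f_A\|_p\le C(e^{2\eps}\kappa)^{|B|}e^{I_B}\|f_{A\setminus B}\|_p,\qquad
 I_B:=\sum_{i\in B}H(\xi_i|\xi_{B^c})-H(\xi_B|\xi_{B^c}),
\end{equation}
where $H$ is the Shannon entropy.

Let $h_t\in[0,\log a]$ be the average of $H(\xi_i|\xi_{B^c})$ over all $B\subset A$
with $|B|=t$ and all $i\in B$. Put $\bar h_t=(h_1+\dots+h_t)/t$. By the chain rule
the average of $H(\xi_B|\xi_{B^c})$ is $t\bar h_t$. The average of $I_B/t$ is
therefore
\[
 h_t-\bar h_t=(t-1)(\bar h_t-\bar h_{t-1}).
\]
Choose $t_0\ge2$ with $C\le e^{\eps t_0}$, and then $t_1$ with
$\eps\sum_{t=t_0}^{t_1}(t-1)^{-1}>\log a$. If $|A|\ge t_1$, these averages cannot
exceed $\eps$ for all $t_0\le t\le t_1$. Hence there is a set $B\subset A$ with
$|B|\ge t_0$ and $I_B\le\eps|B|$, and \eqref{eq:block} becomes
$\|f_A\|_p\le(e^{4\eps}\kappa)^{|B|}\|f_{A\setminus B}\|_p$.

Starting from $A=[n]$, we remove such sets until fewer than $t_1$ coordinates are
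left. It follows that $\|T^{\ot n}\|_{p,E}\le C'(e^{4\eps}\kappa)^n$ with $C'$
independent of $n$. Now let $\eps\downarrow0$ and $\kappa\downarrow\kappa_0$.
\end{proof}

\section{The two-point inequality}\label{sec:two}

The condition $\|\tau_z\|_{p,X}\le1$ means that
\begin{equation}\label{eq:two}
 \|x+zy\|^p+\|x-zy\|^p\le\|x+y\|^p+\|x-y\|^p,\qquad x,y\in X.
\end{equation}
For $X=\C$ this is the inequality studied in \cite{We,IN}. As in those papers we
test it to second order. We need two elementary identities.

A real symmetric bilinear form on $\C$ can be written as
$Q(h,k)=a\Re(h\bar k)+\Re(chk)$ with $a\in\R$ and $c\in\C$. Since
$Q(h,h)-Q(zh,zh)=4Q(uh,vh)$, we have
\begin{equation}\label{eq:form}
 \min_{|h|=1}\big(Q(h,h)-Q(zh,zh)\big)=|1-z^2|\,(a\cos\alpha(z)-|c|),
 \qquad z\in\D.
\end{equation}
Secondly, $\pm1$ and $\pm z$ are the vertices of a parallelogram. If
$U\in C^2(\C;\R)$ has Hessian $Q_w$ at the point $w$, then
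\begin{equation}\label{eq:par}
 U(1)+U(-1)-U(z)-U(-z)=\int_{-1}^1\int_{-1}^1Q_{su+tv}(u,v)\,ds\,dt .
\end{equation}

\begin{lem}\label{lem:local}
Let $X$ be a Banach space, let $z_0\in\D$, and let $g$ be a standard Gaussian or
a Rademacher variable. If $\E\|x+z_0gy\|^p\le\E\|x+gy\|^p$ for all $x,y\in X$,
then \eqref{eq:two} holds for every $z\in\D$ with $\alpha(z)\le\alpha(z_0)$.
\end{lem}

\begin{proof}
Fix $x,y$, and let $U$ be the convolution of $w\mapsto\|x+wy\|^p$ with a smooth
compactly supported probability density on $\C$. Then $U$ is smooth and convex,
its derivatives grow polynomially, and
\[
 \E U(w+\eps z_0gh)\le\E U(w+\eps gh),\qquad w,h\in\C,\ \eps>0.
\]
Taylor's formula gives $Q_w(z_0h,z_0h)\le Q_w(h,h)$. By convexity the coefficient
$a$ of $Q_w$ is nonnegative. Hence \eqref{eq:form} shows that $Q_w(u,v)\ge0$ for
all $w$ as soon as $\alpha(z)\le\alpha(z_0)$. We apply \eqref{eq:par} and let the
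density concentrate at $0$.
\end{proof}

By this lemma and continuity in $z$, there is a unique number
$\vartheta_p(X)\in[0,\pi/2]$ such that, for $z\in\D$,
\[
 \|\tau_z\|_{p,X}\le1\quad\Longleftrightarrow\quad\alpha(z)\le\vartheta_p(X).
\]

\begin{lem}\label{lem:split}
For $Y\neq\{0\}$ and $1<p,s<\infty$ we have
$\min\{\vartheta_s(Y),\theta_p\}\le\vartheta_p(Y)\le\theta_p$.
\end{lem}

\begin{proof}
The Hessian of $|w|^p$ at $1$ is $p$ times the quadratic form
\[
 q_p(h):=(p-1)(\Re h)^2+(\Im h)^2=\tfrac p2|h|^2+\tfrac{p-2}2\Re(h^2).
\]
By \eqref{eq:form}, $q_p(zh)\le q_p(h)$ for all $h$ if and only if
$\alpha(z)\le\theta_p$. This gives the upper bound.

Let $\alpha(z)\le\min\{\vartheta_s(Y),\theta_p\}$. To prove \eqref{eq:two} we may
assume that $\dim Y=2$, by passing to a subspace of $Y\oplus_sY$. Put
$N(x):=(\int\|Gx\|^s\eta(G)\,dG)^{1/s}$, where $\eta$ is a smooth probability
density on $GL(Y)$ supported near the identity. This norm approximates
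$\|\cdot\|$, is smooth away from $0$, and satisfies \eqref{eq:two} with exponent
$s$.

Let $N(x)=1$, let $x^*$ be the complex norming functional of $x$, and write
$y=hx+y_0$ with $x^*(y_0)=0$. We have
$N(x+ty)=|1+th|\,N(x+t(1+th)^{-1}y_0)$, and $DN(x)$ vanishes on $\C y_0$. Expanding
in $t\in\R$ we obtain, for every exponent $b>1$,
\[
 D^2(N^b)(x)(y,y)=b\,\big(q_b(h)+D^2N(x)(y_0,y_0)\big).
\]
For $b=s$ the left side does not increase when $y$ is replaced by $zy$. Taking
$h=0$ we see that the same is true of the last term. Since
$\alpha(z)\le\theta_p$, it is then true of the left side for $b=p$, and by
homogeneity this holds at every $x\ne0$. For linearly independent $x,y$ we may now
apply \eqref{eq:par} to $U(w)=N(x+wy)^p$. Inequality \eqref{eq:two} follows by
approximation.
\end{proof}

We can now define the exponent of a Banach space. We let $r(E)\in[2,\infty]$ be
the number determined by
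\[
 \theta_{r(E)}=\vartheta_2(E_2^\infty),\qquad\text{and we put}\qquad
 \Theta_p(E):=\min\{\theta_p,\theta_{r(E)}\}.
\]

\begin{thm}\label{thm:exponent}
For all $1<p<\infty$ we have $\vartheta_p(E_p^\infty)=\Theta_p(E)$. That is, for
$z\in\D$,
\[
 \nu_{p,E}(\tau_z)\le1\quad\Longleftrightarrow\quad\alpha(z)\le\Theta_p(E).
\]
\end{thm}

\begin{proof}
Write $a_p(E)=\vartheta_p(E_p^\infty)$. Clearly
$\vartheta_s(\ell^s(E_s^\infty))=a_s(E)$. For $s<p$, Theorem \ref{thm:change} and
Lemma \ref{lem:split} thus give
\[
 a_p(E)\ge\min\{a_s(E),\theta_p\}.
\]
As $\tau_z$ equals its transpose, $a_p(E)=a_{p'}(E^*)$. The inequality therefore
holds for all $p$ and $s$. In particular $a_p(E)\ge\min\{a_2(E),\theta_p\}$ and
$a_2(E)\ge a_p(E)$. Finally, $a_p(E)\le\theta_p$ by Lemma \ref{lem:split}.
\end{proof}

The passage from Gaussian to Rademacher variables takes place in the next result.

\begin{prop}\label{prop:exp}
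Let $z\in\D$ with $\alpha(z)>\Theta_p(E)$. In both the Gaussian and the Rademacher
case there is a constant $c>1$ such that $\|T_z^{(n)}\|_{p,E}\ge c^n$ for all $n$.
\end{prop}

\begin{proof}
The Rademacher case is contained in Theorem \ref{thm:exponent}. In the Gaussian
case the norms are increasing and submultiplicative in $n$. If the assertion
fails, they are all finite and $\lim_n\|T_z^{(n)}\|_{p,E}^{1/n}\le1$.

Let $\E_j$ be the conditional expectations for an increasing sequence of finite
partitions into intervals which generates the Borel sets of $(\R,\gamma_1)$. We
regard $S_j=\E_jT_z^{(1)}\E_j$ as a matrix. Since
$\|S_j^{\ot n}\|_{p,E}\le\|T_z^{(n)}\|_{p,E}$, Theorem \ref{thm:stable} shows that
$\|S_j\|_{p,E_p^\infty}\le1$. Let $g$ be the coordinate function. Then $S_j1=1$ and
$S_jg\to zg$ in $L^p(\gamma_1)$, so that
\[
 \E\|x+zgy\|^p\le\E\|x+gy\|^p,\qquad x,y\in E_p^\infty .
\]
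Lemma \ref{lem:local} and Theorem \ref{thm:exponent} give
$\alpha(z)\le\Theta_p(E)$, a contradiction.
\end{proof}

\section{The angle in Pisier's theorem}\label{sec:analytic}

Let $Q_0,\dots,Q_k$ be operators on $L^p(S,\mu)$, with $\mu$ $\sigma$-finite, and
let $d$ be the Hamming distance on $\{-1,1\}^k$. A \emph{cubical dilation} of
$(Q_j)$ consists of a $\sigma$-finite measure space $\Sigma$ and measure preserving
maps $X_\delta:\Sigma\to S$, $\delta\in\{-1,1\}^k$, such that
\[
 \int_\Sigma f(X_\delta)g(X_{\delta'})=\int_S(Q_{d(\delta,\delta')}f)\,g\,d\mu,
 \qquad f\in L^p(S),\ g\in L^{p'}(S).
\]

\begin{lem}\label{lem:dilation}
If $(Q_j)_{j=0}^k$ has a cubical dilation, then for all $z\in\C$,
\[
 \Big\|\sum_{j=0}^k\binom kju^{k-j}v^jQ_j\Big\|_{p,E}
 \le\|\tau_z^{\ot k}\|_{p,E}.
\]
\end{lem}

\begin{proof}
For $F\in L^p(S)\ot E$ and $G\in L^{p'}(S)\ot E^*$ put
$\widetilde F(\delta,\cdot)=F(X_\delta)$ and $\widetilde G(\delta,\cdot)=G(X_\delta)$.
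With the uniform probability measure on the cube, these functions have the same
norms as $F$ and $G$. The entries of $\tau_z^{\ot k}$ are
$u^{k-d(\delta,\delta')}v^{d(\delta,\delta')}$, whence
\[
 \langle\tau_z^{\ot k}\widetilde F,\widetilde G\rangle
 =\sum_{j=0}^k\binom kju^{k-j}v^j\langle Q_jF,G\rangle .
\]
The functions $G$ are norming, and the result follows.
\end{proof}

A $C_0$-semigroup $(P_t)$ of positive contractions on $L^p(S)$ will be called
\emph{cubical} if $(P_{jt})_{j=0}^k$ has a cubical dilation for all $t>0$ and
$k\ge1$.

\begin{ex}\label{ex:cubical}
Let $(\mu_t)$ be a continuous convolution semigroup of symmetric probability
measures on a second countable locally compact abelian group. It is cubical: take
$X_\delta=x+\sum_{j:\delta_j=1}Y_j$, where $x$ is distributed according to Haar
measure and the $Y_j$ are independent with law $\mu_t$. This includes
$(T^{(n)}_{e^{-t}})$ in the Rademacher case.

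The Ornstein-Uhlenbeck semigroup is cubical as well. The matrix
$(e^{-td(\delta,\delta')})$ is a tensor power of a positive definite $2\times2$
matrix, so we can take centred jointly Gaussian vectors $X_\delta$ with covariances
$e^{-td(\delta,\delta')}I$.
\end{ex}

\begin{thm}\label{thm:analytic}
Let $0<\theta'<\Theta_p(E)$. Every cubical semigroup extends to an analytic
semigroup on $L^p(S;E)$ which satisfies $\|P_\zeta\|_{p,E}\le C$ for
$|\arg\zeta|\le\theta'$. The constant $C$ depends only on $E$, $p$ and $\theta'$.
\end{thm}

\begin{proof}
Put $\theta=\Theta_p(E)$ and fix $\frac\pi2-\theta<\phi<\frac\pi2-\theta'$. We
claim that for some $c>0$ the generator $-A$ of every cubical semigroup on
$L^p(S;E)$ satisfies
\begin{equation}\label{eq:res}
 \|(A-\lambda)F\|\ge c|\lambda|\|F\|,\qquad F\in\mathsf D(A),\ |\arg\lambda|\ge\phi .
\end{equation}
Suppose that this is false. After rescaling time and passing to a subsequence, we
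find cubical semigroups $(P_t^i)$, unit vectors $F_i$, and a number $\lambda$ with
$|\lambda|=1$ and $|\arg\lambda|\ge\phi$, such that $\|(A_i-\lambda)F_i\|\to0$. For
each $t>0$,
\[
 \|P_t^iF_i-e^{-t\lambda}F_i\|
 =\Big\|\int_0^te^{-(t-s)\lambda}P_s^i(A_i-\lambda)F_i\,ds\Big\|\to0 .
\]
Lemma \ref{lem:dilation} gives
$\|(uI+vP_t^i)^k\|_{p,E}\le\|\tau_z^{\ot k}\|_{p,E}$. Letting first $i\to\infty$ and
then $k\to\infty$, we deduce from Theorem \ref{thm:exponent} that
\[
 |1-v(1-e^{-t\lambda})|=|u+ve^{-t\lambda}|\le1\qquad\text{if }\alpha(z)\le\theta .
\]
As $t\downarrow0$ we obtain $\Re(v\lambda)\ge0$. Now $v=w/(1+w)$ with
$w=(1-z)/(1+z)$, so $\arg v$ takes every value in $(-\theta,\theta)$. It follows that
$|\arg\lambda|\le\frac\pi2-\theta$, a contradiction.

By \eqref{eq:res}, the resolvent set of $A$ meets the connected set
$\{\lambda\ne0:|\arg\lambda|\ge\phi\}$ in a relatively open and closed subset. This
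subset contains the negative axis. Hence $\|\lambda(A-\lambda)^{-1}\|\le1/c$ on the
whole set. The contour integral representation of analytic semigroups
\cite[Section II.4]{EN} completes the proof.
\end{proof}

The angle is optimal, both for the Ornstein-Uhlenbeck semigroup and on the cube.
This follows from Proposition \ref{prop:exp}, since
$\alpha(e^{-t\zeta})\to|\arg\zeta|$ as $t\downarrow0$.

\begin{rem}
Let $P$ be the transition matrix of any finite reversible Markov chain, acting on
$L^p$ of its stationary measure. One stationary step is a cubical dilation of
$(I,P)$. If $|\arg\zeta|<\Theta_p(E)$, Lemma \ref{lem:dilation} for $E_p^\infty$
shows that $\|I-\frac\zeta k(I-P)\|_{p,E_p^\infty}\le1$ for large $k$. Taking $k$-th
powers and using Theorem \ref{thm:stable} we get
\[
 \|(e^{-\zeta(I-P)})^{\ot n}\|_{p,E}=e^{o(n)} .
\]
Up to subexponential factors, the Gaussian angle thus works for the tensor powers
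of every such chain.
\end{rem}

\section{The chaos projections and Meyer's multiplier theorem}\label{sec:chaos}

To pass from a sector to the whole lens we extrapolate Bernstein polynomials, an
idea which goes back to Butzer \cite{Bu}. We need nodes of linear size and weights
of small exponential growth. Products over squares like the one below are familiar
from approximation theory on the cube \cite{Sp}.

\begin{lem}\label{lem:extra}
For every $\eps>0$ there are constants $K,C$ with the following property. For each
$M\ge1$ there are finitely many integers $1\le k_i\le KM$ and real numbers $a_i$
with $\sum_i|a_i|\le Ce^{\eps M}$, such that $P(0)=\sum_ia_iP(1/k_i)$ for all
polynomials $P$ of degree at most $M$.
\end{lem}

\begin{proof}
Choose $0<\eta<1$ with $2\eta\log(2e/\eta)<\eps$. Put $L=\lceil\eta M\rceil$ and
$n=L+M\le2M$. For $L\le i\le n$ let $y_i=n^3/i^2$ and $k_i=\lceil y_i\rceil$. Then
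$k_i\le9M/\eta^2$, $k_i\le(1+1/n)y_i$ and $|y_i-y_j|\ge2|i-j|$. Hence
\[
 |k_i-k_j|\ge|y_i-y_j|\Big(1-\frac1{2|i-j|}\Big),\qquad i\ne j.
\]
Lagrange interpolation gives the required identity with
$a_i=\prod_{j\ne i}k_i/(k_i-k_j)$. Since
$\prod_{l=1}^n(1-\frac1{2l})\ge\frac1{2\sqrt n}$, we have
\[
 |a_i|\le4en\prod_{L\le j\le n,\,j\ne i}\frac{j^2}{|j^2-i^2|}.
\]
The same product taken over $1\le j\le n$, $j\ne i$, equals
$2\,n!^2/((n-i)!(n+i)!)\le2$. Removing the factors with $j<L$ increases it by at most
$(n^L/L!)^2\le(2e/\eta)^{2L}$. Thus $|a_i|\le16eM(2e/\eta)^{2\eta M+2}$, and it
remains to sum over the $M+1$ indices.
\end{proof}

We are now in a position to prove the main result.

\begin{thm}\label{thm:main}
Let $E$ be a Banach space. Then $r(E)<\infty$ if and only if $E$ is $K$-convex. Let
$1<p<\infty$ and $\theta=\min\{\theta_p,\theta_{r(E)}\}$. In both the Gaussian and the
Rademacher case the following assertions hold.
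\begin{enumerate}[(i)]
\item If $\theta'<\theta$, then $\|T_z^{(n)}\|_{p,E}$ is bounded uniformly in
$n\ge1$ and in $z\in\D$ with $\alpha(z)\le\theta'$.
\item If $z\in\D$ and $\alpha(z)>\theta$, then $\|T_z^{(n)}\|_{p,E}\ge c^n$ for some
$c>1$ and all $n\ge1$.
\item $\displaystyle\limsup_{m\to\infty}\|J_m\|_{p,E}^{1/m}
=\cot\frac\theta2=\sqrt{\max\{p,p',r(E)\}-1}$.
\end{enumerate}
\end{thm}

\begin{proof}
Assertion (ii) is Proposition \ref{prop:exp}. To prove (i) we may assume that
$\theta>0$. Let $\Lambda$ be the closure of $\{z\in\D:\alpha(z)\le\theta\}$. All
constants below are independent of $n$, and $F$ is an $E$-valued polynomial in $n$
variables.

\emph{Step 1.} We show that for every $\eps>0$,
\begin{equation}\label{eq:degree}
 \|T_zF\|_p\le C_\eps e^{2\eps M}\|F\|_p,\qquad z\in\Lambda,\ \deg F\le M.
\end{equation}
The operators $(T_{1-2j/k})_{j=0}^k$ have a cubical dilation. In the Gaussian case
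take $X_\delta=k^{-1/2}\sum_j\delta_jg_j$ with independent standard Gaussian vectors
$g_j$. In the Rademacher case take $X_\delta=(x_i\delta_{b_i})_{i\le n}$, with
independent uniform $x_i\in\{-1,1\}$ and $b_i\in\{1,\dots,k\}$. In either case the
coordinate pairs of $(X_\delta,X_{\delta'})$ are independent and have correlation
$1-2d(\delta,\delta')/k$. By Lemma \ref{lem:dilation},
\[
 B_k(z):=\sum_{j=0}^k\binom kju^{k-j}v^jT_{1-2j/k}\qquad\text{satisfies}\qquad
 \|B_k(z)\|_{p,E}\le\|\tau_z^{\ot k}\|_{p,E}.
\]
By Theorems \ref{thm:stable} and \ref{thm:exponent}, $\nu_{p,E}(\tau_z)\le1$ on
$\Lambda$. Given $\eta>0$, each point of $\Lambda$ thus has a neighbourhood on which
$\|\tau_z^{\ot l}\|_{p,E}\le e^{\eta l}$ for one fixed $l$. Submultiplicativity and
compactness yield
\begin{equation}\label{eq:bern}
 \|B_k(z)\|_{p,E}\le C_\eta e^{\eta k},\qquad z\in\Lambda,\ k\ge1.
\end{equation}
On the $m$-th chaos, $B_k(z)$ is multiplication by
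\[
 k^{-m}\frac{d^m}{dt^m}\Big|_{t=0}(ue^t+ve^{-t})^k
 =k^{-m}\sum_{i=0}^m\binom ki\frac{d^m}{dt^m}\Big|_{t=0}(z\sinh t+\cosh t-1)^i .
\]
This is a polynomial in $1/k$ of degree at most $m$ with constant term $z^m$. With
the nodes and weights of Lemma \ref{lem:extra} we therefore have
$T_zF=\sum_ia_iB_{k_i}(z)F$. Taking $\eta=\eps/K$ in \eqref{eq:bern} proves
\eqref{eq:degree}.

\emph{Step 2.} Fix $0<b<1$. By Theorem \ref{thm:analytic} and Example
\ref{ex:cubical}, $\|T_z\|_{p,E}$ is bounded on
$\{0\}\cup\{e^{-\zeta}:|\arg\zeta|<\theta/2\}$. This set contains a disc around $0$,
and hence a convex open neighbourhood $G$ of $[0,b]$. Let $\psi:\D\to G$ be a
conformal bijection with $\psi(0)=0$, and let $\psi(w_0)=b$. Consider the Taylor
expansion
\[
 T_{\psi(w)}F=\sum_{M\ge0}w^MF_M,\qquad w\in\D.
\]
Cauchy's estimates give $\|F_M\|_p\le C\|F\|_p$. Moreover $\deg F_M\le M$, because
$\psi^m$ vanishes to order $m$ at $0$. Choose $\eps>0$ with $|w_0|e^{2\eps}<1$. For
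$z\in\Lambda$, \eqref{eq:degree} gives
\[
 \|T_{bz}F\|_p\le\sum_{M\ge0}|w_0|^M\|T_zF_M\|_p\le C_b\|F\|_p .
\]
Consequently $\|T_z\|_{p,E}$ is bounded on compact subsets of
$\{z\in\D:\alpha(z)<\theta\}$. The points close to $1$ with $\alpha(z)\le\theta'$ are of
the form $e^{-\zeta}$ with $|\arg\zeta|\le(\theta+\theta')/2$, and Theorem
\ref{thm:analytic} applies to them. The points close to $-1$ are covered by the
isometry $T_{-1}$. This proves (i).

\emph{Step 3.} Let $\rho\in[1,\infty]$ be the limit superior in (iii). By (i),
\eqref{eq:alpha} and Cauchy's estimates on the circles of radius less than
$\tan(\theta/2)$, we have $\rho\le\cot(\theta/2)$. Conversely, if $0<b<1/\rho$, then
$\|T_{ib}\|_{p,E}\le\sum_mb^m\|J_m\|_{p,E}<\infty$, so that $2\arctan b\le\theta$ by
(ii). Hence $\rho=\cot(\theta/2)$. The second equality in (iii) follows from
$\cot^2(\theta_q/2)=\max\{q,q'\}-1$.

If $r(E)<\infty$, the same Cauchy estimates show that $J_1$ is bounded, so $E$ is
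$K$-convex. If $E$ is $K$-convex, Pisier's theorem and (ii) show that
$\theta_{r(E)}>0$.
\end{proof}

In \cite[Lemma 6.4]{Ma} the constants
\[
 C_N:=\sup_{t>0}e^{Nt}\|T_{e^{-t}}(I-J_0-\dots-J_{N-1})\|_{p,E},\qquad N\ge1,
\]
are shown to be finite for UMD spaces by means of Meyer's inequalities. They govern
Meyer's multiplier theorem. Indeed, if $\phi(m)=\sum_{k\ge0}a_km^{-k}$ for $m\ge N$,
then writing $m^{-k}$ as a Laplace transform gives
\[
 \Big\|\sum_{m\ge N}\phi(m)J_m\Big\|_{p,E}\le C_N\sum_{k\ge0}|a_k|N^{-k}.
\]
Finiteness of $C_N$ in $K$-convex spaces already follows from Pisier's bound for
$\|J_m\|$. Theorem \ref{thm:main} gives the exact rate.

\begin{cor}
Let $E$ be $K$-convex. In both the Gaussian and the Rademacher case all $C_N$ are
finite, and
\[
 \limsup_{N\to\infty}C_N^{1/N}=\sqrt{\max\{p,p',r(E)\}-1}.
\]
\end{cor}

\begin{proof}
Call the right side $\rho$. Letting $t\to\infty$ gives $C_N\ge\|J_N\|_{p,E}$. For the
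upper bound let $\rho<\rho_1<\rho_2$, so that $\|J_m\|_{p,E}\le C\rho_1^m$. With
$x=e^{-t}$, the operator to be estimated is
\[
 \sum_{m\ge N}x^{m-N}J_m=x^{-N}T_x-\sum_{m<N}x^{m-N}J_m .
\]
We use the left side if $x\le1/\rho_2$ and the right side otherwise. Summing
geometric series we obtain $C_N\le C'\rho_2^N$.
\end{proof}

In our notation, van Neerven's results \cite[(1.5), (1.6)]{vN} say that
$r(L^q)=\max\{q,q'\}$, and that $r(E)\ge\max\{p_E',q_E\}$ for an infinite dimensional
$K$-convex space with type and cotype indices $p_E$ and $q_E$. We finish by showing
that this inequality can be strict. The interpolated matrix norms used below were
studied by Pisier \cite{Pi10}.

\begin{ex}\label{ex:interp}
Let $p=2$ and $0<\beta<1$. Let $B_0$ and $B_1$ be the spaces of matrices of a given
size with the norms $\||T|\|_{2,\C}$ and $\|T\|_{2,\C}$, and let $\nu$ be the norm of
the complex interpolation space $[B_0,B_1]_\beta$. Conditions \eqref{eq:axioms} follow
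by interpolation. Proposition \ref{prop:realise} gives a space $E$ with
$\|T\|_{2,E}=\nu(T)$ for all $T$. We claim that $\theta_{r(E)}=\beta\pi/2$.

The norm of $B_1^*$ is the trace norm. The unit ball of $B_0^*$ is the convex hull of
the matrices $(x_ic_{ij}y_j)$ with $\|x\|_2,\|y\|_2,|c_{ij}|\le1$. Both norms are
submultiplicative for tensor products. By duality and bilinear interpolation
\cite[Chapter 4]{BL}, so is the dual norm of $\nu$. It follows that
$\nu(T^{\ot n})\ge\nu(T)^n$, so $\nu_{2,E}=\nu$. We have to show that
$\nu(\tau_z)\le1$ if and only if $\alpha(z)\le\beta\pi/2$.

Write $(1-z)/(1+z)=be^{i\varphi}$ with $b>0$ and $|\varphi|=\alpha(z)$. If
$|\varphi|\le\beta\pi/2$, put $w(\zeta)=be^{i\varphi\zeta/\beta}$ and
$z(\zeta)=(1-w(\zeta))/(1+w(\zeta))$ for $0\le\Re\zeta\le1$. Then $|z(\zeta)|\le1$, and
$z(\zeta)$ is real for $\Re\zeta=0$. The family $\tau_{z(\zeta)}$ shows that
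$\nu(\tau_z)\le1$.

Conversely, let $\nu(\tau_z)\le1$. By weak$^*$-compactness there is a bounded analytic
family on the strip which equals $\tau_z$ at $\beta$, and whose boundary values lie
almost everywhere in the unit balls of $B_0$ and $B_1$. After averaging with its
conjugate by the flip, it has diagonal entries $U(\zeta)$ and off-diagonal entries
$V(\zeta)$, and $|U\pm V|\le1$. By the maximum principle $U+V\equiv1$, and $|U-V|<1$ in
the interior. On the line $\Re\zeta=0$ we have $|U|+|V|\le1$. As $U$ and $V$ do not
vanish identically, they are positive almost everywhere there. Thus $\arg(V/U)$ is
harmonic, is bounded by $\pi/2$ in modulus, and vanishes on that line. Evaluating at
$\beta$ gives $\alpha(z)\le\beta\pi/2$, and the claim follows.

Put $q=2/\beta$. The $2^n\times n$ matrix $(2^{-n/2}\delta_i)_{\delta,i}$ and its
transpose have norm $\sqrt n$ in $B_0$ and norm $1$ in $B_1$. Hence the type $2$ and
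cotype $2$ constants of $E$ on $n$ vectors are at most $n^{1/2-1/q}$, so that
$p_E\ge q'$ and $q_E\le q$. However $\beta\pi/2<\arccos(1-\beta)=\theta_q$, which means
that $r(E)>q$. The spaces $L^q\oplus L^{q'}$ and $E\oplus L^q\oplus L^{q'}$ therefore
have the same type and cotype indices, while their chaos projections on $L^2$ grow at
different exponential rates.
\end{ex}

\end{document}
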